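# Hamilton decompositions of sparse expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every large $d$-regular graph or digraph on $n$ vertices with normalized spectral gap $\gamma$ and $d\ge(\gamma^{-1}\log n)^{300}$ decomposes into Hamilton cycles, together with one perfect matching in the case of a graph of odd degree. For general expanders, exact decompositions were previously known only for linear degree. The theorem proves a conjecture of Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov for all degrees above a fixed power of $\log n$, under a much weaker spectral hypothesis. It also gives a short proof, without the regularity lemma, of the Kühn–Osthus theorem on robust outexpanders, and hence of Kelly's conjecture for large tournaments.

## 1. Introduction

An $(n,d,\lambda)$-graph is a $d$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $\lambda$. Glebov, Krivelevich and Szabó [8] found asymptotically optimal coverings by Hamilton cycles for random graphs, and for suitable $(n,d,\lambda)$-graphs with $d=\Theta(n)$. They asked for exact results for random graphs, and for asymptotic results for pseudorandom graphs as sparse as $d=n^{\varepsilon}$.

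The random graph question is now settled [9, 2, 4]. For regular expanders, the strongest possible answer to both the covering and the packing problem is a *Hamilton decomposition*: a partition of the edges into Hamilton cycles. The best previous results are as follows.

* **Exact decompositions.** Kühn and Osthus [11, 12] proved that regular robust expanders of *linear* degree, directed or undirected of even degree, have Hamilton decompositions.
* **Approximate decompositions.** Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [3] proved that an $(n,d,\lambda)$-graph with $d/\lambda\ge C(\varepsilon)$ has $(1-\varepsilon)d/2$ edge-disjoint Hamilton cycles and can be covered by $(1+\varepsilon)d/2$ Hamilton cycles. They conjectured that there is a Hamilton decomposition whenever $d$ is even and $d/\lambda$ exceeds an absolute constant.
* **Small spectral gaps.** Bradač and Janzer [1] proved that $\lambda\le(1-\gamma)d$ and $d\ge(\gamma^{-1}\log n)^{C}$ force one Hamilton cycle, and proved a bipartite analogue. Müyesser [13] improved the degree bound in the non-bipartite case to $C\gamma^{-6}\log^3n$. Iterating these results gives $\Omega(\gamma d)$ edge-disjoint cycles.

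We obtain exact decompositions under hypotheses of the last kind. Throughout, $n$ is larger than an absolute constant, and $\gamma\in(0,1]$ may depend on $n$.

**Theorem 1.** *Let $G$ be a $d$-regular graph on $n$ vertices with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, where $d\ge(\gamma^{-1}\log n)^{300}$. Suppose that $\lambda_2\le(1-\gamma)d$, and that either $\lambda_n\ge-(1-\gamma)d$ or $G$ is bipartite. Then $G$ decomposes into $\lfloor d/2\rfloor$ Hamilton cycles and, if $d$ is odd, one perfect matching. Moreover, its edges can be covered by $\lceil d/2\rceil$ Hamilton cycles.*

In particular, the conjecture of [3] holds for all $d\ge(2\log n)^{300}$, already when $d/\lambda\ge2$. We do not settle it for smaller $d$, and we have not optimized the exponent.

Theorem 1 follows from a directed theorem. Our digraphs have no loops, but may have opposite edges and **up to two parallel copies of each edge**. A digraph is $d$-regular if all indegrees and outdegrees equal $d$.

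Write $\Pi$ for the square matrix, of the size required by the context, with equal entries and row sums $1$. If all row and column sums of a nonnegative square matrix $M$ equal $d$, put $\lambda(M)=\|M-d\Pi\|$, using the operator norm. This is the second singular value of $M$.

**Theorem 2.** *Let $D$ be a $d$-regular digraph on $n$ vertices with $d\ge(\gamma^{-1}\log n)^{270}$. Suppose that one of the following holds.*

1. *The adjacency matrix $M$ of $D$ satisfies $\lambda(M)\le(1-\gamma)d$.*
2. *$D$ is bipartite with sides $W_1,W_2$, and both $M[W_1,W_2]$ and $M[W_2,W_1]$ have $\lambda\le(1-\gamma)d$.*

*Then $D$ decomposes into $d$ directed Hamilton cycles.*

We give two applications. A digraph without parallel edges is a *robust $(\nu,\tau)$-outexpander* if, whenever $\tau n<|S|<(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ inneighbours in $S$.

**Corollary 3.** *Every $d$-regular robust $(\nu,\tau)$-outexpander with $n^{-1/2000}\le\nu\le\tau\le\min\{1/3,d/(2n)\}$ has a Hamilton decomposition.*

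For constant parameters this is the existence statement in the main theorem of [11]. That theorem implies Kelly's conjecture, that regular tournaments have Hamilton decompositions, for large $n$.

**Corollary 4.** *If $(\log n)^{300}/n\le p\le1/2$, then with high probability the random digraph $D(n,p)$ can be covered by exactly $\max\{\Delta^+,\Delta^-\}$ Hamilton cycles.*

This answers the directed form of the exact covering question of [8] in this range. Ferber, Kronenberg and Long [6] proved the asymptotic version, and Ferber and Mond [7] proved the exact packing counterpart.

### Method

We split $D$ into regular pieces. Each piece is a cyclic chain of regular bipartite expanders together with a sparse remainder. Within a piece, think of each future Hamilton cycle as a colour.

For each group of three or four colours we reserve a *router* in a short segment of the chain. However these colours are completed outside the segment, the router can be recoloured so that each becomes a single cycle. The main new ingredient is a gadget that exchanges two endpoints in one colour, preserves all connections in the other colours, and uses **all of its edges in both states**. A few colours cover the sparse remainder, and König's theorem then distributes all remaining edges.

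Several ideas come from earlier work. Splitting by many random layerings is used in [6]. Reserving structures in different intervals of a blown-up cycle and finishing by 1-factorization is inspired by [11]. Sorting networks and routers for a single spanning structure appear in [10, 13]; the latter paper credits Hamilton routers to Bowtell, Montgomery, Müyesser and Pokrovskiy. Conditioned random walks are used for connections in [1]. The submatrix estimate (2) below is taken from [13], following [5].

## 2. Preliminaries

In Sections 2–5 we fix $D$ as in Theorem 2, with vertex set $V$, and put
$$g=\gamma/4,\qquad L=2\lceil 2g^{-1}\log n\rceil,\qquad m=L^6 .$$
Then $m$ is even, $\log n\le L$, $1/g=o(L)$, and
$$m^{44}\le d\le 2n .$$
All asymptotic estimates are uniform in the parameters. Edges are counted with multiplicity.

We use Chernoff bounds, including the hypergeometric version, and the following standard facts.

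* A matrix whose absolute row and column sums are at most $c$ has norm at most $c$.
* A regular bipartite multigraph decomposes into perfect matchings (König). Hence a regular digraph decomposes into 1-regular spanning subdigraphs.
* Let $f$ be a nonnegative integer function on the vertices of a bipartite multigraph with sides $A,B$, with $f(A)=f(B)$. By max-flow min-cut, there is a subgraph with degrees $f$ if and only if
$$e(S,S')\ge f(S)+f(S')-f(A)\quad\text{for all }S\subseteq A,\ S'\subseteq B.\tag{1}$$
* Let $Y$ be a function of independent uniform permutations of total length $n$, which changes by at most $c$ under a transposition. By Azuma's inequality, $|Y-\mathbb EY|=O(c\sqrt{n\log n})$ with probability at least $1-n^{-10}$.
* (Matrix Bernstein [14, Theorem 1.6].) Let $Z_j$ be independent mean-zero matrices with at most $n$ rows and columns and with $\|Z_j\|\le c$. Suppose that $\sum\mathbb EZ_jZ_j^{\mathsf T}$ and $\sum\mathbb EZ_j^{\mathsf T}Z_j$ have norm at most $\sigma^2$. Then $\|\sum Z_j\|=O(\sigma\sqrt{\log n}+c\log n)$ with probability at least $1-n^{-10}$.

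Let $F$ have at most $n$ rows and columns, and let its columns $f_j$ have norm at most $c$. Let $F'$ consist of a uniformly random set of columns of fixed proportion $\kappa$. Then, with probability at least $1-n^{-8}$,
$$\|F'\|\le\sqrt\kappa\,\|F\|+O(c\sqrt{\log n}).\tag{2}$$
To see this, first select columns independently, with indicators $\xi_j$ of mean $\kappa$. Apply matrix Bernstein to $(\xi_j-\kappa)f_jf_j^{\mathsf T}$, with norm bound $c^2$ and $\sigma^2=\kappa c^2\|F\|^2$. Then condition on the number of selected columns being equal to its mean, which has probability at least $1/(n+1)$.

Call an $r$-regular bipartite multigraph an *$r$-expander* if its biadjacency matrix has $\lambda\le(1-g)r$.

**Lemma 5.**

(a) *A subgraph of an $r$-expander with equally many vertices on both sides and minimum degree greater than $(1-g/2)r$ has a perfect matching.*

(b) *Suppose a bipartite multigraph has equal sides, all degrees $(1\pm\eta)b$ with $\eta\le g/12$, and biadjacency matrix $M$ with $\|M-b\Pi\|\le(1-g)b$. Then it has an $r$-regular spanning subgraph for every integer $0\le r\le(1-8\eta/g)b$.*

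*Proof.* In the setting of (b), let the sides $A,B$ have size $N$, and put $E=M-b\Pi$. Both $E\Pi$ and $\Pi E$ have norm at most $\eta b$. Thus $E$ is within $2\eta b$ in norm of $(I-\Pi)E(I-\Pi)$, and
$$\|M-gb\Pi\|=\|E+(1-g)b\Pi\|\le(1-g+2\eta)b.$$
Consequently, sets $S,T$ on opposite sides, of sizes $s$ and $t\le\min\{s,N/2\}$, satisfy
$$e(S,T)\le(1-g+2\eta)b\sqrt{st}+gbst/N\le(1-g/2+2\eta)bs.\tag{3}$$

(a) Let the subgraph have sides of size $k$. If it has no perfect matching, there are sets $S,S'$ on opposite sides, with no edge of the subgraph between them, such that $|S|+|S'|=k+1$ and $|S|\le|S'|$. All its edges at $S$ then end in a set $T$ of size $|S|-1\le k/2$. This contradicts (3) for the expander, with $\eta=0$ and $b=r$.

(b) We check (1). By symmetry assume $s=|S|\le|S'|$. Put $T=B\setminus S'$ and $t=|T|$. We need $e(S,S')\ge r(s-t)$, so assume $t<s$, which gives $t\le N/2$. If $s-t\le gs/4$, then (3) gives
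$$e(S,S')\ge(g/2-3\eta)bs\ge b(s-t).$$
Otherwise, the degree bounds give $e(S,S')\ge b(s-t)-2\eta bs\ge(1-8\eta/g)b(s-t)$. ∎

## 3. Splitting into layered pieces

In case 1 of Theorem 2, put $\rho=1$ and $W_1=V$. In case 2, put $\rho=2$. Indices of the sets $W_x$ are read modulo $\rho$. Let
$$N=\lceil n/m\rceil,\qquad z=(mN-n)/\rho,$$
so that $z$ is an integer with $0\le z<m$.

A *frame* consists of a partition $V=A_1\cup\dots\cup A_m$ into *layers* $A_x\subseteq W_x$ and a set $Z\subseteq A_1$ of size $z$. The first $m-\rho$ layers have size $N$, and the last $\rho$ have size $N-z$. Put
$$B_{m-\rho}=A_{m-\rho+1}\cup Z,\qquad B_m=A_1\setminus Z,\qquad B_x=A_{x+1}\ \text{ otherwise}.$$
The sets $B_x$ also partition $V$. We have $B_x\subseteq W_{x+1}\setminus A_x$ and $|B_x|=|A_x|$.

An edge has *type* $(x,y)$ if its tail is in $A_x$ and its head is in $B_y$. Necessarily $x\equiv y\pmod\rho$. The edge *fits* the frame if $x=y$. Along fitting edges, the layer index increases by one, except that it returns to $1$ from $m$ and may also do so from $m-\rho$. Hence:

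**(F)** For every $y\le m-2$, a directed walk along fitting edges reaches $A_y$ within $m$ steps. In particular, every directed cycle of fitting edges meets $A_y$.

A set of edges is *balanced* if, for every $x$, it has as many tails in $A_x$ as heads in $B_x$. A *packet* is a balanced set of one, two or three vertex-disjoint edges.

A *piece* is an edge-disjoint union $R\cup H$ of digraphs on $V$ such that, for some frame and some integers
$$r\ge m^{21},\qquad 1\le h\le r/m^4,$$
the following hold.

* $R$ is the union of $r$-expanders $R_x$, $x\in[m]$, where $R_x$ is directed from $A_x$ to $B_x$. We call these the *blocks*.
* $H$ is $h$-regular, and its edges can be partitioned into packets.

**Proposition 6.** *The edges of $D$ can be partitioned into pieces.*

*Proof.* Put
$$K=m^{22},\qquad\varepsilon=m^{-10},\qquad\theta=\rho/m,\qquad h_0=\lfloor d/(Km^5)\rfloor.$$
Set aside edge-disjoint $h_0$-regular spanning subdigraphs $H_0^1,\dots,H_0^K$. The remaining digraph $D'$ is regular of degree $d'\ge(1-m^{-5})d$. Its matrix from $W_x$ to $W_{x+1}$ has $\lambda\le(1-4g+m^{-5})d\le(1-3g)d'$.

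**Step 1: random frames.** Choose $K$ independent uniformly random frames. Note that $|A_x|/|W_x|=(1+O(m^2/n))\theta$. With high probability, all of the following hold.

1. Every edge of $D'$ fits $(1\pm\varepsilon)K\theta$ frames.
2. In every frame and for every $x$, the bipartite graph of $D'$-edges from $A_x$ to $B_x$ has all degrees $(1\pm\varepsilon)\theta d'$.
3. Its matrix $M_x$ satisfies $\|M_x-\theta d'\Pi\|\le(1-3g+O(1/m))\theta d'$.
4. In frame $i$, the digraph $H_0^i$ has $(1\pm\varepsilon)\mu$ edges of each type $(x,y)$ with $x\equiv y\pmod\rho$, where $\mu=\rho h_0n/m^2$.

Indeed, an edge fits a frame with probability $(1+O(m^2/n))\theta$, and $\varepsilon^2K\theta\ge m$. Chernoff bounds therefore give item 1, and their hypergeometric version gives item 2.

For item 3, let $M'$ be the matrix of $D'$ from $W_x$ to $W_{x+1}$. The rows and columns of $M'-d'\Pi$ have norm at most $\sqrt{2d}$. Apply (2) to sample the rows $A_x$, and again to sample the columns $B_x$ from $W_{x+1}\setminus A_x$. Both proportions are $(1+O(1/m))\theta$, and the additive error is $O(\sqrt{d\log n})=o(\theta d'/m)$.

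In item 4, the expected count is $(1+O(m^2/n))\mu$, and exchanging two vertices changes the count by at most $4h_0$. The deviation is thus $O(h_0\sqrt{n\log n})=o(\varepsilon\mu)$. Since $Km^2\le n$, a union bound covers all these events. Fix frames satisfying items 1–4.

**Step 2: regular blocks.** Independently assign each edge of $D'$ to a uniformly random frame that it fits. Put $b=d'/K$. For a given frame and index $x$, consider the assigned edges from $A_x$ to $B_x$, and let $M_x^*$ be their matrix.

Each eligible edge is present independently with probability $(1+O(\varepsilon))/(K\theta)$. Hence $\mathbb EM_x^*$ is within $O(\varepsilon b)$ in norm of $M_x/(K\theta)$. Apply Chernoff bounds, and matrix Bernstein with $\sigma^2=O(b)$. Since $\sqrt{b\log n}=o(\varepsilon b)$, we can fix an assignment for which all these bipartite graphs have degrees $(1+O(\varepsilon))b$ and satisfy
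$$\|M_x^*-b\Pi\|\le(1-2g)b.$$

Let $r=\lfloor(1-m^{-9})b\rfloor\ge m^{21}$. By Lemma 5(b), each of these graphs has an $r$-regular spanning subgraph. Passing to it deletes $O(b/m^9)$ edges at each vertex, so it has
$$\lambda\le(1-2g+O(m^{-9}))b\le(1-g)r.$$
Let $R^i$ be the union of these $r$-expanders for frame $i$.

The unused edges of $D'$ form a regular digraph of degree $K(b-r)$. Split it into $K$ regular spanning subdigraphs, each of degree $O(b/m^9)=O(h_0/m^4)$, and add one to each $H_0^i$. The resulting digraph $H^i$ is regular of some degree $h$ with $h_0\le h\le 2h_0\le r/m^4$. Its type counts in frame $i$ satisfy
$$\mu_{xy}=(1+O(m^{-2}))\mu\qquad(x\equiv y\!\!\pmod\rho).$$

**Step 3: packets.** Fix $i$. Form a directed multigraph on $[m]$, with loops allowed, that has $\mu_{xy}$ edges from $x$ to $y$. Vertex $x$ has indegree and outdegree $h|A_x|$.

Treat each residue class modulo $\rho$ separately, and fix an element $o$ of the class. For all $x,y\ne o$ with $\mu_{xy}>\mu_{yx}$, remove $\mu_{xy}-\mu_{yx}$ triangles $o\to x\to y\to o$. This is possible because it needs only $O(\mu/m)$ edges of each type involving $o$.

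The remaining multiplicities are symmetric on pairs not containing $o$. Indegrees still equal outdegrees, so they are symmetric on all pairs. The remainder therefore splits into loops and 2-cycles. This partitions $H^i$ into balanced sets of at most three edges.

Among all such partitions, choose one minimizing the number of intersecting pairs of edges that lie in the same part. Suppose that $e$ meets another edge of its part $Q$. At most $12h$ edges meet $V(Q)$, and at most $12h$ edges lie in parts containing an edge that meets $e$. There are more than $24h$ edges of the same type as $e$, so some such edge $e'$ is in neither category. Exchanging $e$ and $e'$ preserves balance and reduces the number of intersecting pairs, a contradiction. Thus all parts are packets. ∎

It remains to decompose a single piece into Hamilton cycles. Fix a piece $R\cup H$ and its frame for the next two sections.

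## 4. Routers

### 4.1. Selecting disjoint structures

Call $U\subseteq V$ *sparse* if every vertex is joined to $U$ by at most $gr/10$ edges of $R$, counting both directions.

**Lemma 7.** *Let $1/g\le w\le4m$ and $1\le\Lambda\le n^2$. For each $j$ in a finite set $J$, suppose a random experiment produces a set $X_j\subseteq V$ of size at most $w$, and has a "good" outcome with probability at least $1/2$. Suppose also that*
$$\sum_{j\in J}\mathbb P(v\in X_j)\le\Lambda\qquad\text{for every }v\in V.$$
*Then one can choose good outcomes for at least $|J|/(1000w\Lambda)$ indices so that their sets are pairwise disjoint and have sparse union.*

*Proof.* Run the experiments independently, and independently activate each with probability $\delta=1/(100w\Lambda)$. Given the outcome of experiment $j$, the probability that $X_j$ meets another active set is at most $w\Lambda\delta=1/100$. Let $Y$ count the active good experiments whose sets meet no other active set. Then $\mathbb EY\ge0.49\delta|J|$.

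For a vertex $v$, sum over active $j$ the number of $R$-edges between $v$ and $X_j$. The summands are independent and lie in $[0,4w]$. The mean of the sum is at most $2r\Lambda\delta\le gr/50$. The sum therefore exceeds $gr/10$ with probability at most $\exp(-\Omega(gr/w))\le n^{-10}$.

So the event $\mathcal E$ that the union of the active sets is sparse fails with probability at most $n^{-9}$. Since $\delta\ge n^{-4}$, we have $\mathbb E[Y\mathbf 1_{\mathcal E}]\ge\delta|J|/10$. Some outcome attains this bound. ∎

### 4.2. A gadget with three colours

Put $a=2L+2$. We construct an abstract digraph $\Gamma$ with layers $0,\dots,5a$. Every edge goes from one layer to the next and has colour $1$, $2$ or $3$.

A *switch* lies between two consecutive layers. Ignoring directions, it consists of internally disjoint paths of even length between two vertices of the earlier layer, called its *poles*. Each path alternates between two colours. *Flipping* the switch exchanges the two colours on each path. We use four vertex-disjoint switches.

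* The switches $C_{12},C_{23},C_{31}$ have their poles in layers $a,2a,3a$, respectively. The switch $C_{ij}$ is a cycle of length $2a$, coloured alternately $i$ and $j$, and viewed as two paths of length $a$.
* The switch $\Theta$ has its poles in layer $4a$. It consists of paths $P_1,P_2,P_3$ of lengths $2a,2a-2,2a$. Starting from the first pole, $P_i$ is coloured $i,i+1,\dots,i,i+1$, with colours read modulo $3$.

In each switch, each colour that occurs forms a perfect matching of an even cycle. Flipping replaces it by the other perfect matching of that cycle. In $\Theta$, the cycle for colour $i$ is $P_i\cup P_{i-1}$. Thus $\Theta$ has $2a$ edges of colour $1$, and $2a-1$ edges of each other colour.

Suppose a switch has $k$ edges of colour $i$, and let $\sigma$ be any $k$-cycle in the symmetric group on $[2a]$. Going around the even cycle, we can label these $k$ edges by the support of $\sigma$ so that flipping joins, in colour $i$, the tail of edge $j$ to the head of edge $\sigma(j)$. We say that this labelling *realizes* $\sigma$.

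Compose permutations from right to left, and put
$$\alpha=(1\ 2\ \cdots\ a),\qquad\beta=(a\ \ a{+}1\ \cdots\ 2a{-}1),\qquad\pi=\beta\alpha,\qquad\tau=(1\ \ 2a).$$
Then $\pi$ is a $(2a-1)$-cycle and $\tau\pi^{-1}$ is a $2a$-cycle. For each colour, realize $\alpha$ in its first $C$-switch and $\beta$ in its second. In $\Theta$, realize $\tau\pi^{-1}$ in colour $1$, and $\pi^{-1}$ in colours $2$ and $3$.

For each $i\in[3]$ and $j\in[2a]$, now form a directed path of colour $i$ from layer $0$ to layer $5a$, called *strand $(i,j)$*. It passes through all switch edges of colour $i$ with label $j$, and otherwise uses new vertices. Deleting its switch edges leaves subpaths called *wires*. Every wire has length at least $a-1\ge2L$.

This defines $\Gamma$. The strands are edge-disjoint, strands of the same colour are vertex-disjoint, and each layer has at most $6a$ vertices. The first vertices of strands $(1,1)$ and $(1,2a)$ are the *roots*.

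To *flip* $\Gamma$, flip all four switches. The resulting permutation of the strands is $\tau\pi^{-1}\beta\alpha=\tau$ in colour $1$, and $\pi^{-1}\beta\alpha=\mathrm{id}$ in the other colours. We have proved:

**(G)** After flipping $\Gamma$, each colour still consists of $2a$ disjoint paths from the first layer to the last, covering the same vertices as before. The two colour-$1$ paths starting at the roots exchange their last vertices. Every other path, in every colour, keeps its pair of endpoints.

### 4.3. Embedding gadgets

A *segment of length $\ell$* consists of layers $A_y,\dots,A_{y+\ell}$, where $y+\ell\le m-2$, and the $\ell$ blocks between them. In the next two lemmas, we assume that in each block of the segment the *available* edges form an $r'$-regular spanning subgraph, where $r'\ge(1-g/10)r$.

**Lemma 8.** *Given $k$ disjoint pairs of vertices in the first layer of a segment of length $5a$, there are $\Omega(k/L^3)$ vertex-disjoint copies of $\Gamma$ in the available edges whose union is sparse. Each copy respects the layers and has one of the given pairs as its roots.*

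*Proof.* Consider one step of the random walk across a block, forwards or backwards, using available edges. Its transition matrix $P$ is doubly stochastic, has entries at most $4/r$, and satisfies
$$\|P-\Pi\|\le\frac{(1-g)r+(r-r')}{r'}\le1-g/2 .$$
Every nonempty product of such matrices is doubly stochastic with entries at most $4/r$. Every product of at least $L$ of them has all entries $1/N\pm n^{-2}$.

Fix a sequence of $t+1$ layers, with consecutive terms adjacent and $t\ge2L$. A *bridge* from $u$ to $v$ is a uniformly random walk from $u$ to $v$ following this sequence. Let $P_{i,j}$ be the transition matrix from position $i$ to position $j$. For $1\le j\le t/2$, the bridge is at $x$ at time $j$ with probability
$$\frac{P_{0,j}(u,x)P_{j,t}(x,v)}{P_{0,t}(u,v)}\le2P_{0,j}(u,x)\le\frac8r.\tag{4}$$
The corresponding bound from $v$ holds in the second half. If $u$ and $v$ are independent and uniform, then each walk has at most twice the probability that it has under the unconditioned walk with uniform start, because $NP_{0,t}(u,v)\ge1/2$.

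For each given pair, map $\Gamma$ randomly into the segment as follows.

1. Map the roots to the pair. Map all poles and all other strand endpoints to independent uniform vertices of their layers.
2. Map the paths of the switches to independent bridges between the images of their poles.
3. Map the wires to independent bridges between the images of their endpoints.

We claim that any two vertices of $\Gamma$ in the same layer have the same image with probability at most $8/r$.

* If one is internal to a wire, the other is not on that wire. Condition on everything outside the interior of that wire and use (4).
* If both are strand endpoints, the probability is at most $1/N\le2/r$.
* Otherwise both lie in the same switch. If they lie on a common path of the switch, use the comparison with the unconditioned walk, in which two given positions coincide with probability at most $4/r$. If they do not, condition on the poles and the path containing one of them, and apply (4) to the other.

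The map is therefore injective with probability $1-O(L^4/r)\ge1/2$. Call these outcomes good.

Next fix a vertex $\omega$ of $\Gamma$ and a vertex $x$ in the corresponding layer of the segment. By (4), the probability that $\omega$ maps to $x$ is at most $2/N$ if $\omega$ is a switch vertex or a strand endpoint other than a root. It is then at most $4/N$ if $\omega$ is internal to a wire and its nearer endpoint is not a root. In these cases, the sum over the $k\le N/2$ pairs is at most $2$.

If $\omega$ is internal to a wire and its nearer endpoint is a root mapped to $u$, the probability is at most $2P_{0,j}(u,x)$, with $j$ determined by $\omega$. The pairs are disjoint and $P_{0,j}$ is doubly stochastic, so the sum is again at most $2$. For a root itself, the sum is at most $1$.

Apply Lemma 7 to the images of $V(\Gamma)$, with $w=6a(5a+1)$ and $\Lambda=12a$. ∎

### 4.4. Building a router

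Write $U_0,\dots,U_\ell$ for the layers of a segment. A *$c$-router* is a union of $c$ edge-disjoint perfect matchings in each of its blocks, with the following property. For all bijections $\phi_1,\dots,\phi_c:U_\ell\to U_0$, the router's edges can be partitioned into $F_1,\dots,F_c$ so that each
$$F_i\cup\{u\to\phi_i(u):u\in U_\ell\}$$
is a single directed cycle through all vertices of the segment.

**Lemma 9.** *There is an absolute integer constant $C$ such that, for $c\in\{3,4\}$, the available edges of a segment of length $\ell=CL^5$ contain a $c$-router.*

*Proof.* We work in rounds, each using the next $5a$ blocks. In every processed block we choose edge-disjoint perfect matchings of colours $1,\dots,c$. Each colour thus consists of $N$ disjoint paths starting in $U_0$, which we call its *tracks*. We also maintain a graph $Q_i$ whose vertices are the tracks of colour $i$. Initially each $Q_i$ has no edges.

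Suppose some $Q_i$ has $k\ge2$ components. Choose one track from each component, and form $\lfloor k/2\rfloor$ disjoint pairs from their current last vertices. Apply Lemma 8 in the next $5a$ blocks. In the resulting gadgets, let $i$ play the role of colour $1$, and let any two other colours play the roles of $2$ and $3$. Call $i$ the *main colour* of these gadgets.

In each of these blocks, the gadget edges of each colour form a matching, possibly empty. Extend the $c$ matchings one at a time to edge-disjoint perfect matchings. To extend one, delete the vertices it already covers and all edges already coloured. Since the union of the gadgets is sparse, the remaining available graph has minimum degree at least
$$r-gr/10-gr/10-4>(1-g/2)r.$$
Lemma 5(a) gives the extension.

For each new gadget, add to $Q_i$ the edge joining the two tracks through its roots. This reduces the number of components by $\Omega(k/L^3)$. After $O(L^3\log n)=O(L^4)$ rounds, all the graphs $Q_i$ are connected. Choose $C$ so that there is room for these rounds. In each remaining block, take any $c$ edge-disjoint available perfect matchings.

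We now verify the router property. Add the edges $u\to\phi_i(u)$ in colour $i$, so that each colour is a union of disjoint cycles covering the segment. Call a vertex *marked* if it is in the first or last layer of some round. Every cycle contains a marked vertex. For each colour, consider the partition of the marked vertices according to the cycles containing them.

Process the gadgets one at a time. Flip a gadget exactly when its roots currently lie on different cycles of its main colour. The gadgets are edge-disjoint and have marked vertices only in their first and last layers. By (G), a flip therefore merges two classes of the partition for its main colour, and changes no other class in any colour.

At the end, the marked vertices of each original track of colour $i$ still lie on a common cycle of colour $i$. So do the two roots of each gadget with main colour $i$. Since $Q_i$ is connected, colour $i$ is a single cycle. ∎

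## 5. Decomposing a piece

**Proposition 10.** *Every piece $R\cup H$ has a Hamilton decomposition.*

*Proof.* We use $r+h$ colours.

**Step 1: reserve routers for all colours.** Choose $q=\lceil40/g\rceil$ vertex-disjoint segments of length $\ell=CL^5$. There is room because $q(\ell+1)=o(m)$.

Partition the colours into groups of size three or four, and distribute the groups as evenly as possible among the segments. Each segment receives at least $r/(2q)$ and at most $4r/q\le gr/10$ colours. By repeated use of Lemma 9, reserve edge-disjoint routers, one for each group in its segment.

Let $R'$ be $R$ with all router edges removed. Each block of $R'$ is regular, of degree at least $(1-g/10)r$.

Consider a colour whose segment has layers $A_y,\dots,A_{y+\ell}$. A *return system* for this colour is a set of $N$ disjoint directed paths from $A_{y+\ell}$ to $A_y$ whose internal vertices are exactly the vertices outside the segment. Equivalently, it is an acyclic set of edges such that:

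* for each block $R_x$ not in the segment, every vertex of $A_x$ is a tail exactly once and every vertex of $B_x$ is a head exactly once;
* there are no other tails or heads.

It suffices to partition $R'\cup H$ into return systems, one for each colour. These systems define bijections $\phi_i$, and the routers then complete them to Hamilton cycles using every remaining edge.

**Step 2: cover $H$ with a few return systems.** A packet has at most six vertices, so it is disjoint from one of the first seven segments. Assign it to one such segment.

We construct edge-disjoint return systems one at a time, using the following claim.

*Claim. Suppose that at most $r/(100m)$ return systems have been constructed. Let $J$ be the set of unused packets assigned to a given segment. Then there is a return system for that segment consisting of unused edges of $R'$ and at least $|J|/(8000hm^2)$ whole packets of $J$.*

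Let $A_y$ be the first layer of the segment. For each packet in $J$, perform the following experiment. From the head of each of its edges, run an independent directed random walk in $R'$, stopping on reaching $A_y$. By (F), each walk has at most $m$ steps. It meets the segment only at its last vertex, because fitting edges enter the segment only at $A_y$. Let $X$ consist of all vertices of the packet and its walks, so that $|X|\le4m$.

Call the outcome good if the packet edges, followed by their walks, form vertex-disjoint paths and use no edge of an earlier return system. Each random step hits a specified vertex with conditional probability at most $4/r$. It uses an edge of an earlier return system with conditional probability at most $1/(50m)$. The failure probability is thus at most $O(m^2/r)+3/50<1/2$.

The transition matrix of the directed walk in $R'$ is doubly stochastic, since each block is regular. Each vertex is the head of at most $h$ packet edges. So at each time $0,\dots,m$, the expected number of walks at a given vertex, summed over all experiments, is at most $h$. Counting also the tails of packet edges, we get
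$$\sum_J\mathbb P(v\in X)\le(m+2)h\le2hm .$$

Apply Lemma 7 with $w=4m$ and $\Lambda=2hm$. We obtain a union $F$ of disjoint paths with sparse vertex set, containing the required number of packets. The edge set $F$ is balanced, since it consists of packets and fitting edges.

For each block $R_x$ outside the segment, delete from $A_x$ all tails of edges of $F$, and from $B_x$ all heads of edges of $F$. The remaining sides have equal size. The unused edges of $R'$ between them have minimum degree at least
$$r-\frac{gr}{10}-\frac{gr}{10}-\frac r{100m}>(1-g/2)r.$$
Lemma 5(a) gives a perfect matching. Add all these matchings to $F$.

The resulting edge set has the tails and heads required of a return system. It is also acyclic. A cycle containing a packet edge would follow the attached walk to $A_y$. A cycle containing no packet edge would meet $A_y$ by (F). Both are impossible, because no vertex of $A_y$ is a tail. This proves the claim.

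There are at most $hn\le2n^2$ packets. Repeated use of the claim therefore covers all of them with
$$O(hm^2\log n)=o(r/m)$$
return systems. In particular, the hypothesis of the claim holds throughout. Each segment has at least $r/(2q)\ge r/m$ colours, so we can assign these systems to distinct colours of the appropriate segments. Call those colours *special*.

**Step 3: distribute all remaining edges.** Fix a block $R_x$. Let $c_x$ be the number of colours whose segment contains this block. Let $t_x$ be the number of special colours whose segment does not contain it.

Every vertex of $A_x$ has $r+h$ outgoing edges in the piece. Exactly $c_x$ lie in routers, and exactly $t_x$ lie in the return systems already constructed. All the others lie in $R_x$, since $H$ has been covered. The same holds for incoming edges at vertices of $B_x$.

The unused part of $R_x$ is therefore regular of degree $r+h-c_x-t_x$. This is exactly the number of nonspecial colours whose segment does not contain $R_x$. By König's theorem, we can split it into perfect matchings and give one to each of those colours.

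Do this for every $x$. Each nonspecial colour receives one perfect matching in every block outside its segment. By (F) their union is acyclic, so it is a return system. Every edge of $R'\cup H$ has now been used exactly once, as required. ∎

Propositions 6 and 10 prove Theorem 2.

## 6. Consequences

### Proof of Theorem 1

Suppose first that $d$ is even. Partition $E(G)$ into cycles, and orient each cycle in one of its two directions, independently and uniformly. The resulting digraph is $(d/2)$-regular, with adjacency matrix
$$\tfrac12A(G)+\tfrac12\sum_C\xi_CS_C .$$
Here the $\xi_C$ are independent signs, and $S_C$ is the skew-symmetric adjacency matrix of a fixed cyclic orientation of $C$.

The matrix $S_C$ is supported on $V(C)$ and has norm at most $2$. Every vertex lies on $d/2$ cycles, so $\|\sum S_CS_C^{\mathsf T}\|\le2d$. By matrix Bernstein, some orientation satisfies
$$\Big\|\sum_C\xi_CS_C\Big\|=O(\sqrt{d\log n})\le\gamma d/2.$$
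It satisfies the hypotheses of Theorem 2 with degree $d/2$ and gap $\gamma/2$. In the bipartite case we use that $\lambda_2$ is the second singular value of the biadjacency matrix. Forgetting directions gives a Hamilton decomposition of $G$.

If $d$ is odd, then $n$ is even. Replace every edge by two opposite edges and apply Theorem 2 to find a Hamilton cycle $C_0$ of $G$. Let $F\subseteq C_0$ be a perfect matching. The graph $G-F$ satisfies the spectral hypothesis with gap $\gamma/2$. Since $(d-1)/2\ge(4\gamma^{-1}\log n)^{270}$, the preceding argument decomposes it into Hamilton cycles. Together with $C_0$, these form a cover of size $(d+1)/2$. ∎

### Proof of Corollary 3

Consider the bipartite graph whose biadjacency matrix is the adjacency matrix $M$ of the digraph. Its second eigenvalue is $\lambda(M)$. Take sets $S,T$ on its two sides, of sizes $s,t$ with $s+t\le n$. The number of edges leaving $S\cup T$ is
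$$\partial=d(s+t)-2e(S,T)\ge d|s-t|.$$
There are three cases.

* If $s\le d/2$, then $2e(S,T)\le ds+st\le ds+dt/2$, so $\partial\ge dt/2$. Together with $\partial\ge d(s-t)$, this gives $\partial\ge d(s+t)/5$.
* If $|s-t|\ge\nu n/2$, then $\partial\ge\nu dn/2$.
* Otherwise $\tau n<s<(1-\tau)n$. At least $\nu n/2$ vertices outside $T$ then have at least $\nu n$ inneighbours in $S$, so $\partial\ge\nu^2n^2/2$.

In all cases $\partial\ge(\nu^2/2)d(s+t)$. Cheeger's inequality says that conductance at least $\varphi$ implies $\lambda_2\le(1-\varphi^2/2)d$. Thus we may take $\gamma=\nu^4/8$. Since $d\ge n^{1-1/2000}$ and $(\gamma^{-1}\log n)^{270}\le n^{0.54+o(1)}$, Theorem 2 applies. ∎

### Proof of Corollary 4

Put $d=np$, $\Delta=\max\{\Delta^+,\Delta^-\}$ and $f^\pm(v)=\Delta-d^\pm(v)$. Let $M$ be the adjacency matrix. By Chernoff bounds and matrix Bernstein, for a suitable $\xi=\Theta(\sqrt{d\log n})$, with high probability all degrees are $d\pm\xi/2$ and $\|M-d\Pi\|\le\xi$. Hence $0\le f^\pm\le\xi$, and
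$$\big|e(S,T)-p|S||T|\big|\le\xi\sqrt{|S||T|}\qquad\text{for all }S,T.\tag{5}$$

We also need the following property, which holds with high probability.

**(D)** Each of $f^+,f^-$ vanishes on at most $\log^2n$ vertices, and is at least $\sqrt d$ on all but $o(n)$ vertices.

Indeed, the outdegrees are independent copies of $Y\sim\operatorname{Bin}(n-1,p)$. Let $k$ be largest with $n\mathbb P(Y\ge k)\ge\log n$. Then $k\le d+\xi$, and the central limit theorem gives $(k-d)/\sqrt d\to\infty$. Since $\mathbb P(Y=k+1)/\mathbb P(Y=k)\to1$, we have $n\mathbb P(Y\ge k)\le3\log n$. So with high probability between $1$ and $\log^2n$ vertices have outdegree at least $k$. By Chebyshev's and Markov's inequalities, with high probability only $o(n)$ have outdegree above $k-\sqrt d$. The same argument applies to indegrees, proving (D).

We claim that there is a subdigraph $F$ with outdegrees $f^+$ and indegrees $f^-$. Otherwise (1) fails for some $S,S'$, and by symmetry we may assume $1\le s=|S|\le|S'|$. With $T=V\setminus S'$, this means
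$$e(S,S')+f^-(T)<f^+(S)\le\xi s .$$
By (5), $s\le2\xi/p$. Hence $f^-(T)=O(n\log n)$, and (D) gives $|T|=o(n)$. Property (D) also gives $|T|\le\xi s+\log^2n\le2\xi s$. Using (5) again,
$$e(S,V)\le\xi s+ps|T|+\xi\sqrt{2\xi}\,s=o(ds).$$
This contradicts the degree bounds, proving the claim.

Now double the edges of $F$. The resulting digraph is $\Delta$-regular, has multiplicity at most two, and has $\lambda\le2\xi\le\Delta/2$. Theorem 2 decomposes it into $\Delta$ Hamilton cycles, which cover $D(n,p)$. No smaller cover exists, since a Hamilton cycle uses one incoming and one outgoing edge at each vertex. ∎

## References

[1] D. Bradač and O. Janzer, *Hamiltonicity of regular sublinear expanders*, arXiv:2605.15043.

[2] N. Draganić, S. Glock, D. Munhá Correia and B. Sudakov, *Optimal Hamilton covers and linear arboricity for random graphs*, Proc. Amer. Math. Soc. (2025).

[3] N. Draganić, J. Kim, H. Lee, D. Munhá Correia, M. Pavez-Signé and B. Sudakov, *Hamilton cycles in pseudorandom graphs: resilience and approximate decompositions*, arXiv:2507.22807.

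[4] N. Draganić and M. Krivelevich, *Efficient Hamilton covers and linear arboricity of random graphs*, arXiv:2607.14881.

[5] A. Ferber, J. Han, D. Mao and R. Vershynin, *Hamiltonicity of sparse pseudorandom graphs*, Combin. Probab. Comput. 34 (2025).

[6] A. Ferber, G. Kronenberg and E. Long, *Packing, counting and covering Hamilton cycles in random directed graphs*, Israel J. Math. 220 (2017).

[7] A. Ferber and A. Mond, *Minimum degree edge-disjoint Hamilton cycles in random directed graphs*, STOC 2025.

[8] R. Glebov, M. Krivelevich and T. Szabó, *On covering expander graphs by Hamilton cycles*, Random Structures Algorithms 44 (2014); arXiv:1111.3325.

[9] D. Hefetz, D. Kühn, J. Lapinskas and D. Osthus, *Optimal covers with Hamilton cycles in random graphs*, Combinatorica 34 (2014).

[10] J. Hyde, N. Morrison, A. Müyesser and M. Pavez-Signé, *Spanning trees in pseudorandom graphs via sorting networks*, Proc. Amer. Math. Soc. (2025).

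[11] D. Kühn and D. Osthus, *Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments*, Adv. Math. 237 (2013), 62–146.

[12] D. Kühn and D. Osthus, *Hamilton decompositions of regular expanders: applications*, J. Combin. Theory Ser. B 104 (2014), 1–27.

[13] A. Müyesser, *Hamiltonicity of mildly pseudorandom regular graphs*, arXiv:2609.35766.

[14] J. A. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012), 389–434.
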